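\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[subsection]{Examples}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\length}{length}
\newcommand{\bbA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
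\newcommand{\cF}{\mathcal F}
\newcommand{\scG}{\mathscr G}
\newcommand{\scE}{\mathscr E}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\wdh}{\widehat}

\title[Torsors over ramified regular rings]{Torsors over ramified regular rings and applications to the Nisnevich and purity conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a regular semilocal ring of dimension three and let $f$ be an element whose zero locus contains enough regular curves, e.g., a regular parameter. We show that every unramified, generically totally isotropic torsor under a reductive group over $R[1/f]$ extends to $R$. This carries Gabber's theorem on vector bundles over to reductive groups. It proves the Nisnevich conjecture in dimension three for unramified and for henselian $R$, whatever the ramification of $R/fR$. We also prove the purity conjecture of Colliot-Th\'el\`ene and Sansuc for three families of ramified henselian regular local rings of arbitrary dimension.
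\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Gille and Neher \cite{GN} show that much of the theory of reductive group schemes over semilocal rings survives over LG-rings. Their method is to recognize a statement as an open condition, which can be tested over the residue fields. Two central problems on torsors over a regular semilocal domain $R$ are not of this kind. Let $K$ be the fraction field of $R$ and let $G$ be a reductive $R$--group scheme.

\begin{enumerate}
\item[(N)] (\emph{Nisnevich conjecture} \cite{Nis,Fed,Ces2}) If $R/fR$ is regular and $G_{R/fR}$ is totally isotropic, every generically trivial $G$--torsor over $R[1/f]$ is trivial.
\item[(P)] (\emph{Purity conjecture} \cite[6.4]{CTS}) A class in $H^1(K,G)$ which is unramified at all primes of height one comes from $H^1(R,G)$.
\end{enumerate}

Conjecture (N) is known if $R$ contains a field \cite{Fed,Ces2}. For $G=\GL_n$ it is a question of Quillen, answered for arbitrary regular local rings by Gabber \cite{Gab} in dimension $3$ and recently by Li \cite{Li} in dimension $4$. Nisnevich \cite{Nis} studied quasi-split groups in dimension $2$. Conjecture (P) is known in dimension $2$ \cite[6.13]{CTS} and for a list of particular groups, see \cite{Ces1,EKW}.

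The standard approach to both problems fibres $\Spec R$ in smooth curves. In mixed characteristic it is not available if $R$ or $R/fR$ is ramified. Recent progress on ramified rings of arbitrary dimension, such as \cite{Tur}, concerns quadratic forms. In this paper we treat reductive groups of all types. Our main results are the following.

\begin{enumerate}
\item\label{i1} Let $\dim R\le 3$, and suppose that each closed point of height $3$ in $V(f)$ lies on a regular local curve inside $V(f)$. Then a $G$--torsor $P$ over $R[1/f]$ extends to $R$ as soon as it is unramified and $\Aut(P)_K$ is totally isotropic (\ref{main}).
\item\label{i2} In dimension $\le 3$, conjecture (N) holds if $R$ is unramified or henselian, with no condition on the ramification of $R/fR$. For the remaining $R$ of dimension $\le 3$ it follows from the Grothendieck--Serre conjecture for $(R,G)$ (\ref{nis}).
\item\label{i3} Let $R$ be an excellent henselian regular local ring of any dimension and of residue characteristic $p$. Then (P) holds for all $G$ in each of these cases (\ref{pur}):
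\begin{itemize}
\item $\wdh R$ is a power series ring over an arbitrary regular local ring of dimension $\le 3$;
\item the tangent cone of $R/pR$ is a quadric with a smooth rational point;
\item $p$ is a unit times a monomial in at most four regular parameters, with some exponent prime to $p$.
\end{itemize}
\end{enumerate}

The hypothesis on $f$ in \eqref{i1} is much weaker than the regularity of $R/fR$, and it cannot be omitted (\ref{exa}). We do not prove (N) or (P) in general. Our results on (N) stop at dimension $3$, and above that dimension our results on (P) need both the henselian hypothesis and a restriction on the ramification.

For \eqref{i1} we remove the singularities of a torsor by blowing up regular curves, all of them lying over $V(f)$. We then modify the torsor by unipotent elements until it descends again. Isotropy guarantees that these modifications do not change the torsor over $R[1/f]$. Without isotropy the same argument gives (P) in dimension $3$. We use this, together with formal patching on a rational curve, to prove \eqref{i3}.

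Several ingredients are borrowed. The effect of blowing up a curve on a reflexive sheaf was found by Bakker, Oswal, Shankar and Yao \cite[\S5.1]{BOSY}. Modifying a torsor along an auxiliary divisor on which the group is isotropic is an idea of Fedorov and Panin \cite{FP}. The patching in \S\ref{sec:pur} is in the style of Harbater and Stevenson \cite{HS}.
\medskip

{\em Organization of the paper.} In \S\ref{sec:pre} we collect facts on torsors defined outside codimension two and on torsors over the projective line. Blow-ups are the subject of \S\ref{sec:blow} and modifications that of \S\ref{sec:mod}. We prove \eqref{i1} and \eqref{i2} in \S\ref{sec:ext}, and \eqref{i3} in \S\ref{sec:pur}. Appendix~\ref{app} constructs the auxiliary divisors.
\smallskip

{\em Notation.} Regular rings and schemes are noetherian. Reductive group schemes have connected fibres. For a $G$--torsor $E$, the inner twist $\Aut(E)$ has the same Dynkin scheme as $G$, so the two groups have the same types of parabolic subgroups. We write $\Par(G)$ for the smooth projective scheme of parabolic subgroups and $\Par_{\mathbf t}(G)$ for its part of type $\mathbf t$. As in \cite{GN}, a citation such as [XXVI, 2.5] refers to \cite{SGA3}.

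\section{Torsors (extension, the projective line)}\label{sec:pre}

Throughout, $R$ is a regular semilocal domain with fraction field $K$, and $G$ is a reductive $R$--group scheme. We fix a closed embedding $G\subset\SL_N$ \cite[3.2]{Th}. The quotient $\GL_N/G$ is affine \cite[9.4.1, 9.7.7]{Alp}.

\subsection{Big open sets}\label{big}
Let $W$ be a regular integral $R$--scheme. An open subset is \emph{big} if its complement has codimension $\ge2$. Let $E$ be a $G$--torsor over a big open $U$. Its associated vector bundle of rank $N$ extends uniquely to a coherent reflexive sheaf $\cV(E)$ on $W$.

Wherever $\cV(E)$ is locally free, a reduction of $\cV(E)$ to $G$ is a section of an affine morphism. Such sections extend uniquely across codimension $2$. Hence $E$ extends uniquely to the locally free locus of $\cV(E)$, cf.~\cite[6.13]{CTS}. We call this the \emph{maximal extension} of $E$. The complement of this locus is the \emph{singular set}; it has codimension $\ge3$.

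A torsor over the function field of $W$ is \emph{unramified} at a point $x$ of codimension one if it extends to $\cO_{W,x}$. If $P$ is a torsor over a dense open $X\subset W$ whose generic fibre is unramified at all such points, then $P$ extends to a big open. Indeed, only finitely many such $x$ lie outside $X$. For each of them, spread out a model over $\cO_{W,x}$, shrink its domain until the generic isomorphism with $P$ is defined on the overlap, and glue.

\begin{lem}\label{restr}
Let $R$ be local, let $E$ be a torsor over a big open $U\subset \Spec R$, and let $\q\in U$ be such that $R/\q$ is regular. Then the restriction of $E$ to $U\cap V(\q)$ extends to a big open of $V(\q)$.
\end{lem}

\begin{proof}
We may assume $\q\ne0$, so that $\q$ contains a regular parameter $t$. The singular set of $E$ has codimension $\ge 3$. Hence the maximal extension of $E$ is defined on a big open of $V(t)$ containing $\q$. We conclude by induction on the height of $\q$.
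\end{proof}

\subsection{Torsors over the projective line}\label{line}
Let $H$ be a reductive group over a field $k$. We will use the following theorem, see \cite[3.8, 3.10]{Gi1} and \cite{Ans}.

\smallskip
{\em An $H$--torsor over $\PP^1_k$ which is trivial at a rational point is induced from $\cO(1)$ by a cocharacter $\lambda\colon \mathbb G_{m,k}\to H$. In particular, it is generically trivial.}
\smallskip

Over $\bar k$ every torsor has this form. The class of $\lambda$ modulo the coroot lattice is its \emph{degree}, which can be computed from any Borel reduction \cite[5.8]{Ho}. We call a torsor \emph{neutral} if its degree is zero. Constant torsors are neutral.

For a $G$--torsor over $\PP^1_S$, where $S$ is a connected $R$--scheme, either all fibres over $S$ are neutral or none is. Indeed, \'etale locally on $S$ the group is split and the torsor has a Borel reduction \cite[Thm.~1]{DS}, and degrees of line bundles are locally constant.

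\subsection{Isotropy and elementary elements}
A parabolic subgroup is \emph{strictly proper} if, in every geometric fibre, its image in each simple factor of the adjoint group is a proper subgroup. A reductive group over a semilocal ring is \emph{totally isotropic} if it has a strictly proper parabolic subgroup.

Let $(Q,Q')$ be a pair of opposite parabolic subgroups. A point of the group is \emph{elementary} for $(Q,Q')$ if it is a product of points of $\rad^u(Q)$ and $\rad^u(Q')$. Over an affine base these unipotent radicals are isomorphic, as pointed schemes, to vector bundles [XXVI, 2.5].

In the next lemma we view a torsor over $\PP^1_k$ as glued from its restrictions to $\PP^1_k\setminus\{y\}$ and to the completed local ring at a point $y$. To \emph{reglue by $g$} means to compose the gluing isomorphism with the automorphism $g$.

\begin{lem}\label{field}
Let $E$ be a neutral $H$--torsor over $\PP^1_k$, and let $y$ be a rational point with completed local ring $k[[t]]$. Let $(Q,Q')$ be a pair of opposite parabolic subgroups of $\Aut(E)$ over $k[[t]]$ such that $Q_y$ is minimal or strictly proper. Then regluing $E$ by a suitable elementary $g\in\Aut(E)\big(k((t))\big)$ gives a constant torsor.
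\end{lem}

\begin{proof}
After twisting, $E$ is trivial at $y$. By \ref{line}, it is glued from trivial torsors by $\lambda(t)$ for some cocharacter $\lambda$ of $H$. Since $E$ is neutral, $\lambda$ lifts to the simply connected cover $\prod_iH_i$ of the derived group, where the $H_i$ are almost $k$--simple. Its components in the anisotropic factors are trivial.

Let $H_i$ be isotropic. Then $Q$ induces a proper parabolic subgroup of $H_i$, so the group $H_i(k((t)))^+$ consists of elementary elements \cite[6.2]{BT}. By \cite[Lem.~4.5]{Gi2}, applied to the absolutely almost simple group of which $H_i$ is a Weil restriction,
\[ H_i\big(k((t))\big)=H_i\big(k((t))\big)^+\,H_i\big(k[[t]]\big). \]
Thus $g\,\lambda(t)\in H(k[[t]])$ for some elementary $g$, and regluing by $g$ gives the trivial torsor.
\end{proof}

\section{Blowing up regular curves}\label{sec:blow}

In \S\S\ref{sec:blow}--\ref{sec:ext} we assume $\dim R\le3$.

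\subsection{Centres and towers}\label{tower}
Let $W$ be a regular integral projective $R$--scheme and let $z\in W$ be a closed point of height $3$. A \emph{centre at $z$} is a closed subscheme $\Gamma\subset W$ which is finite over $R$ and is the spectrum of a discrete valuation ring with closed point $z$. Centres at distinct points are disjoint.

The blow-up $\pi\colon W'\to W$ along $\Gamma$ is regular. Its exceptional divisor is $\Theta\cong\PP^1_\Gamma$, and we put $e=\pi^{-1}(z)\cong\PP^1_{k(z)}$. We note two facts.
\begin{enumerate}[label=(\alph*)]
\item\label{towa} Every closed point of $e$ has height $3$ and lies on a centre contained in $\Theta$. Take the section at infinity, or the zero scheme of a monic lift of an irreducible polynomial over $k(z)$.
\item\label{towb} For a field $F$, every morphism $\PP^1_F\to W$ lifts to $W'$. It lifts generically because the fibres of $\pi$ are points or projective lines, and the lift extends because $\pi$ is proper.
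\end{enumerate}
A \emph{tower} is a scheme obtained from $\Spec R$ by finitely many such blow-ups. Each blow-up adds only the curve $e$ to the closed fibres over $R$. These fibres therefore have dimension $\le1$.

\subsection{The length of a singularity}
Let $(A,\m)$ be a regular local ring of dimension $3$ and let $M$ be a finite reflexive $A$--module. Then $M$ has depth $\ge2$ and is locally free on the punctured spectrum. Hence
\[ \ell(M)=\length H^2_\m(M) \]
is finite, and $\ell(M)=0$ if and only if $M$ is free. By local duality, $\ell(M)$ is also the length of $\operatorname{Ext}^1_A(M,A)$. The next lemma is essentially \cite[Lem.~5.4]{BOSY}. We give a short cohomological proof.

\begin{lem}\label{drop}
Let $\pi\colon W'\to\Spec A$ be the blow-up along two members of a regular system of parameters, with closed fibre $e$. Let $M$ be reflexive and not free, and let $M'$ be the reflexive hull of $\pi^*M$. Then
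\[ \textstyle\sum_{z}\ell(M'_z)<\ell(M), \]
where $z$ runs over the closed points of $e$.
\end{lem}

\begin{proof}
Let $Z\subset e$ be the finite set where $M'$ is not free. We may assume $Z\neq\emptyset$. The scheme $W'$ is a divisor of degree one in $\PP^1_A$, and $\cO(\Theta)\cong\cO_{W'}(-1)$. The sequence
\[ 0\to\cO_{\PP^1}(-2)\to\cO_{\PP^1}(-1)\to\cO_{W'}(-1)\to0 \]
shows that $R\pi_*\cO(\Theta)\cong\cO$.

Put $\cF=M'(\Theta)$. The projection formula over the punctured spectrum gives $H^1(W'\setminus e,\cF)\cong H^2_\m(M)$. Since $\cF$ is reflexive and $e$ has codimension $2$, the first cohomology of $\cF$ with supports in $e$ vanishes on every open set. Also $H^2(W',\cF)=0$. We obtain an exact sequence
\[ 0\to H^1(W',\cF)\to H^2_\m(M)\to H^2_e(W',\cF)\to 0 \]
and an inclusion $H^2_Z(W',\cF)\subset H^2_e(W',\cF)$. Therefore
\[ \ell(M)\ \ge\ \length H^1(W',\cF)+\textstyle\sum_{z\in Z}\ell(M'_z). \]
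The group $H^1(W',\cF)$ surjects onto $H^1(e,\cF|_e)$. It remains to see that the latter is non-zero.

Choose a locally free resolution $0\to\cF_1\to\cF_0\to\cF\to0$. It stays exact on $e$, because $\cF$ is free at the generic point of $e$. Let $r$ be the rank of $M$. The line bundles $\det\cF$ and $\cO(r\Theta)$ agree outside $e$, hence everywhere. So $\cF|_e$ has rank $r$ and degree $-r$, and $\chi(\cF|_e)=0$. But $\cF|_e$ has non-zero torsion at the points of $Z$. Thus $h^0(\cF|_e)>0$, and so $h^1(\cF|_e)>0$.
\end{proof}

\begin{lem}[Descent]\label{desc}
In the setting of {\rm\ref{tower}}, a $G$--torsor $E'$ over $W'$ which is constant on $e$ is the pullback of a $G$--torsor over $W$.
\end{lem}

\begin{proof}
Put $A=\cO_{W,z}$ and $\cV=\cV(E')$, and let $I$ be the ideal of $e$ in $W'_A$. The bundle $\cV|_e$ is trivial. The sheaves $I^n/I^{n+1}$ on $e$ are globally generated, so $H^1(e,\cV\otimes I^n/I^{n+1})=0$. By the theorem on formal functions, a basis of $\cV|_e$ lifts to sections over $W'_A$. They form a basis because $W'_A$ is proper over the local ring $A$.

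Hence the restriction of $E'$ to $W\setminus\Gamma$ is not singular at $z$. By \ref{big} it extends to a torsor $E$ over $W$, and $\pi^*\cV(E)=\cV$. The torsors $\pi^*E$ and $E'$ are two reductions of $\cV$ which agree on a dense open. They are therefore equal.
\end{proof}

\section{Elementary modifications}\label{sec:mod}

\subsection{Construction}\label{mod}
Let $W$ be a tower, let $E$ be a $G$--torsor over $W$, and put $\scG=\Aut(E)$. Let $D\subset W$ be an effective Cartier divisor which is finite over $R$. It has finitely many closed points. So it lies in an affine open $\Spec A$ on which it has an equation $d$. Let $\wdh A$ be the $d$--adic completion of $A$.

By formal gluing \cite{MB2}, a torsor over $W$ is the same as a pair of torsors over $W\setminus D$ and $\wdh A$ together with an isomorphism over $\wdh A[1/d]$. Regluing $E$ by $g\in\scG(\wdh A[1/d])$ thus gives a torsor $E^g$ over $W$ which equals $E$ outside $D$. The construction commutes with restriction to closed subschemes.

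Suppose that $g$ is elementary for a pair $(Q,Q')$ of opposite parabolic subgroups of $\scG_{\wdh A}$. Multiplying the coordinates of each unipotent factor of $g$ by a variable $s$, we obtain an elementary $g(s)\in\scG(\wdh A[1/d][s])$. Regluing by $g(s)$ defines a torsor $\scE$ over $W\times\bbA^1$ with
\begin{equation}\label{fam}
\scE|_{s=0}=E,\qquad \scE|_{s=1}=E^g .
\end{equation}

\begin{prop}\label{triv}
In the setting of {\rm\ref{mod}}, suppose that the type $\mathbf t$ of $Q$ is defined over $R$. Let $X\subset W$ be an affine open such that $\scG$ has a parabolic subgroup of type $\mathbf t$ over $\cO_{X,q}$ for every $q\in D\cap X$. Then $E^g|_X\cong E|_X$.
\end{prop}

\begin{proof}
By \eqref{fam} and Quillen patching \cite[3.2.5]{AHW}, it suffices to show that $\scE$ is extended from $B=\cO_{X,q}$ for every $q\in X$. This is clear if $q\notin D$.

Let $q\in D$ and let $\wdh B$ be the $d$--adic completion of $B$. Choose a pair $(Q_1,Q_1')$ of opposite parabolic subgroups of $\scG_B$ with $Q_1$ of type $\mathbf t$. By \cite[Thm.~3.1(a)]{GN}, the subgroups $Q_1$ and $Q$ are conjugate by an element of $\scG(\wdh B)$ which is elementary for $(Q_1,Q_1')$. Moreover, $\rad^u(Q_1)(\wdh B)$ acts transitively on the parabolic subgroups opposite to $Q_1$ [XXVI, 1.8, 4.3.5]. So the two pairs are conjugate by an elementary element. It follows that $g(s)$, viewed in $\scG(\wdh B[1/d][s])$, is elementary for $(Q_1,Q_1')$.

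Thus $g(s)=\mu(v)$, where $\mu\colon\bbA^n_B\to\scG_B$ is a multiplication map of unipotent radicals and $v\in\wdh B[1/d][s]^n$. Given $m$, choose $v'\in B[1/d][s]^n$ congruent to $v$ modulo $d^m\wdh B[s]$. Recall that $\scG_B$ is closed in $\Mat_N$. For $m$ large, the matrix $\mu(v')\mu(v)^{-1}$ has entries in $\wdh B[s]$, so it lies in $\scG(\wdh B[s])$. Hence
\[ g(s)\in\scG\big(\wdh B[s]\big)\cdot\scG\big(B[1/d][s]\big). \]
This says that $\scE$ and $E$ are isomorphic over $B[s]$.
\end{proof}

\section{The extension theorem and the Nisnevich conjecture}\label{sec:ext}

\subsection{The curve condition}
We consider the following condition on a non-zero $f\in R$.
\begin{enumerate}
\item[(C)] Every maximal ideal of height $3$ containing $f$ contains a prime $\p$ such that $f\in\p$ and $R/\p$ is a discrete valuation ring.
\end{enumerate}
It holds if, at each such maximal ideal $\m$, the element $f$ is a multiple of a regular parameter $x$ of $R_\m$. Indeed, take $x\in R$, and choose a second parameter $y\in R$ which is a unit at the other maximal ideals. Then $\p=(x,y)$ is as required. In particular, (C) holds if $R/fR$ is regular.

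\begin{thm}\label{main}
Let $R$ be a regular semilocal domain of dimension $\le 3$ with fraction field $K$, and let $G$ be a reductive $R$--group scheme. Let $0\ne f\in R$, and let $P$ be a $G$--torsor over $R[1/f]$ whose generic fibre is unramified at all primes of height one of $R$.
\begin{enumerate}[label={\rm(\alph*)}]
\item\label{maina} The torsor $P_K$ extends to $R$.
\item\label{mainb} If $f$ satisfies {\rm(C)} and $\Aut(P)_K$ is totally isotropic, then $P$ itself extends to $R$.
\end{enumerate}
\end{thm}

We will deduce the theorem from the following statement, which is suited to induction. By a \emph{line} in an $R$--scheme we mean an $R$--morphism from $\PP^1_F$, where $F$ is a field over $R$.

\begin{prop}\label{ind}
Let $W$ be a tower. Let $E$ be a maximally extended $G$--torsor over a big open $U\subset W$, and let a centre $\Gamma_z$ be given at each point $z$ of the finite set $W\setminus U$. Then there exists a $G$--torsor $E^\sharp$ over $W$ such that
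\begin{enumerate}[label={\rm(\roman*)}]
\item\label{ind1} $E^\sharp_K\cong E_K$;
\item\label{ind2} $E^\sharp$ is neutral on every line in $U$ on which $E$ is neutral.
\end{enumerate}
Suppose in addition that $0\neq f$ lies in the Jacobson radical of $R$, that $W\to\Spec R$ is an isomorphism over $X=\Spec R[1/f]$, that all $\Gamma_z$ lie over $V(f)$, and that $\Aut(E)_K$ is totally isotropic. Then we can also achieve
\begin{enumerate}[label={\rm(\roman*)},start=3]
\item\label{ind3} $E^\sharp|_X\cong E|_X$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on $\sum_z\ell(\cV(E)_z)$. If the sum is zero, we take $E^\sharp=E$. Otherwise pick $z\in W\setminus U$, and let $\pi\colon W'\to W$ be the blow-up along $\Gamma=\Gamma_z$, with $\Theta$ and $e$ as in \ref{tower}.
\smallskip

\emph{Step 1: a torsor over $W'$.} Let $E_1$ be the maximal extension of $\pi^*E$. Its singular points are those of $E$ other than $z$, together with finitely many closed points of $e$. At the former we keep the given centres. At the latter we choose centres inside $\Theta$, using \ref{tower}\ref{towa}. By Lemma~\ref{drop}, the induction hypothesis applies to $E_1$. It yields a torsor $E_1^\sharp$ over $W'$.

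The generic fibre of $\Theta\to\Gamma$ is a line in $\pi^{-1}(U)$ on which $E_1$ is constant. By \ref{ind2}, $E_1^\sharp$ is neutral on this line. By \ref{line}, it is then neutral on $e$.
\smallskip

\emph{Step 2: an auxiliary divisor.} Put $\scG=\Aut(E_1^\sharp)$ and choose a $k(z)$--rational point $y\in e$. If \ref{ind3} is not required, let $Y=\Par(\scG)$, let $Q_y$ be a minimal parabolic subgroup of $\scG_y$, and put $\Sigma=\emptyset$.

If \ref{ind3} is required, let $\mathbf t$ be the type of a strictly proper parabolic subgroup of $\scG_K$. It is defined over $R$, because the scheme of types is finite \'etale. Let $Y=\Par_{\mathbf t}(\scG)$. A proper scheme over a regular local ring with a point over the fraction field has a point over the residue field; this follows from the valuative criterion by induction on the dimension. So we can choose $Q_y\in Y(k(y))$. Let $\Sigma$ be the set of $q\in X$ with $Y(\cO_{X,q})=\emptyset$. It is closed in $X$ and contains no point of height $\le1$. Since $\dim X\le2$, it is a finite set of closed points of $X$.

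In both cases, Proposition~\ref{div} gives an effective Cartier divisor $D\subset W'$, finite over $R$, which contains $y$ and avoids $\Sigma$, together with a section $D\to Y$ through $Q_y$. We use the notation of \ref{mod}. By smoothness, the section lifts to a parabolic subgroup $Q$ of $\scG_{\wdh A}$. Choose an opposite $Q'$ [XXVI, 4.3.5].
\smallskip

\emph{Step 3: modification and descent.} The set $D\cap e$ is finite. The ring $\wdh A[1/d]$ surjects onto the product of the fraction fields of the rings $\wdh\cO_{e,y'}$, $y'\in D\cap e$. At $y$ take the elementary element provided by Lemma~\ref{field}, and at the other points take $1$. Unipotent radicals are vector bundles as schemes, so this family lifts to an elementary $g\in\scG(\wdh A[1/d])$.

By construction, $(E_1^\sharp)^g$ is constant on $e$. By Lemma~\ref{desc} it is isomorphic to $\pi^*E^\sharp$ for a torsor $E^\sharp$ over $W$. Property \ref{ind1} is clear.

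For \ref{ind2}, let a line in $U$ be given on which $E$ is neutral, and lift it to $W'$ by \ref{tower}\ref{towb}. By induction $E_1^\sharp$ is neutral on the lift. By \eqref{fam} and \ref{line}, so is $(E_1^\sharp)^g$.

For \ref{ind3}, note that $D\cap\Sigma=\emptyset$. Proposition~\ref{triv} and the induction hypothesis then give $E^\sharp|_X\cong E_1^\sharp|_X\cong E|_X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \ref{big}, $P$ extends to a torsor $E$ whose singular set consists of maximal ideals of height $3$.

\ref{maina} At each of them choose two regular parameters in $R$, one of which is a unit at the other maximal ideals. They define a centre. Now apply \ref{ind}\ref{ind1} with $W=\Spec R$.

\ref{mainb} By formal gluing, it suffices to extend $P$ after base change to the $f$--adic completion of $R$. This completion is a finite product of regular semilocal domains, flat over $R$, each of which inherits the hypotheses. So we may assume that $f$ lies in the Jacobson radical. Condition (C) provides centres inside $V(f)$, and \ref{ind}\ref{ind3} applies.
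\end{proof}

\begin{cor}[The Nisnevich conjecture in dimension three]\label{nis}
Let $R$ be a regular semilocal domain of dimension $\le3$, and let $f$ satisfy {\rm(C)}, e.g., let $R/fR$ be regular. Let $G$ be a reductive $R$--group scheme such that $G_{R/fR}$ is totally isotropic. Then every generically trivial $G$--torsor $P$ over $R[1/f]$ extends to $R$. It is trivial in each of the following cases:
\begin{enumerate}[label={\rm(\roman*)}]
\item $R$ is flat and geometrically regular over a Dedekind ring, e.g., $R$ is an unramified regular local ring;
\item $R$ is a henselian local ring.
\end{enumerate}
\end{cor}

\begin{proof}
A strictly proper parabolic subgroup of $G_{R/fR}$ lifts to the $f$--adic completion of $R$. Hence Theorem~\ref{main}\ref{mainb} applies over each factor of this completion, and formal gluing extends $P$ to $R$. The extension is generically trivial. It is therefore trivial whenever the Grothendieck--Serre conjecture holds for $(R,G)$. In case (i) this is Liu's theorem \cite[Thm.~1.3]{Liu}. In case (ii) it follows from the case of discrete valuation rings \cite{Guo}, see \cite[6.6.1]{CTS}.
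\end{proof}

For $G=\GL_n$ and a regular parameter $f$, Corollary~\ref{nis} is Gabber's theorem \cite[Ch.~I]{Gab}.

\begin{examples}\label{exa}
(a) The corollary applies to $R=\ZZ[x,y]_{(p,x,y)}$ and $f=p-\varphi(x,y)$ for any $\varphi\in(x,y)^2$. Here $R/fR$ is ramified.

(b) It applies to every regular parameter of $\ZZ_p[[x,y,z]]/(p-\varphi)$, where $\varphi\in(x,y,z)^2$. For $\varphi=xyz$ it also applies to $f=p$, although $V(p)$ is singular.

(c) Condition (C) cannot be dropped. Let $R=\mathbb R[x,y,z]_{(x,y,z)}$ and $f=x^2+y^2+z^2$. The kernel of the row $(x,y,z)$ defines an $\SL_2$--torsor over $R[1/f]$. On a small real sphere around the origin it is the tangent bundle, so it is not trivial. Hence it does not extend to $R$.
\end{examples}

\section{Purity over henselian rings}\label{sec:pur}

In this section the dimension of $R$ is arbitrary. We write $H^1_{\rm nr}(K,G)$ for the set of classes which are unramified at all primes of height one of $R$.

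\begin{thm}\label{pur}
Let $(R,\m,k)$ be an excellent henselian regular local ring with fraction field $K$, and put $p=\operatorname{char}k$. Assume one of the following conditions.
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{pur1} $\wdh R\cong R_0[[w_1,\dots,w_m]]$ for a complete regular local ring $R_0$ of dimension $\le3$.
\item\label{pur2} $p\in\m^2\setminus\m^3$, and the projective quadric defined by the class of $p$ in $\Sym^2(\m/\m^2)$ has a smooth $k$--point.
\item\label{pur3} $p=u\,x_1^{a_1}\cdots x_r^{a_r}$, where $u$ is a unit, $x_1,\dots,x_r$ is part of a regular system of parameters, $r\le4$, all $a_i\ge1$, and some $a_i$ is prime to $p$.
\end{enumerate}
Then, for every reductive $R$--group scheme $G$, the natural maps
\[ H^1(k,G)\longleftarrow H^1(R,G)\longrightarrow H^1_{\rm nr}(K,G) \]
are bijective.
\end{thm}

Condition \ref{pur1} puts no restriction on the ramification of $R_0$, and condition \ref{pur2} puts none on the terms of $p$ of order $\ge3$. We will reduce all three cases to the following proposition.

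\begin{prop}\label{patch}
Let $(S,\n,k)$ be a complete regular local ring, and let
\[ R=S[[x,y]]/(x^ay^b-c), \]
where either $(a,b,c)=(0,1,0)$, or $a,b\ge1$ are coprime and $0\ne c\in\n$. Assume that $R$ is regular. Let $E$ be a $G$--torsor over a big open $U\subset\Spec R$ which contains the generic points of $V(\n R)$. Then $E_K$ extends to $R$.
\end{prop}

\begin{proof}
By [XXIV, 1.21], $G$ comes from $S$. We choose the embedding $G\subset\SL_N$ over $S$.
\smallskip

\emph{Step 1: the closed fibre.} The reduced scheme of $V(\n R)$ has embedding dimension $\le2$. So it lies in a regular closed subscheme $T\subset \Spec R$ of dimension $\le2$. The generic point of $T$ belongs to $U$. By \ref{restr} and \ref{big}, the torsor $E|_{U\cap T}$ extends to $T$. Its fibre at the closed point lifts to a torsor $E_0$ over $S$ [XXIV, 8.1], and $E\cong E_0$ over $U\cap T$ by Hensel's lemma.

After twisting by $E_0$ we may assume that $E$ is trivial at the generic points of $V(\n R)$. We will show that $E_K$ is then trivial. Put $R_n=R/\n^{n}R$, and let $U_n\subset U$ be the punctured spectrum of $R_n$. It is artinian. Since $E$ is smooth, we can choose compatible trivializations of $E$ over all $U_n$.
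\smallskip

\emph{Step 2: coherent data.} The group $G$ is defined in $\Mat_N$ by equations of degree at most some $\delta$. For a coherent sheaf $\cM$ put
\[ \mathbf T(\cM)=\textstyle\bigoplus_{i\le\delta}\Sym^i(\cM^N). \]
A \emph{pair} $(\cM,\cQ)$ consists of $\cM$ and a quotient $\cQ$ of $\mathbf T(\cM)$. The kernel of $\mathbf T(\cM)\to\cQ$ defines a closed subscheme $\mathbf Z(\cM,\cQ)$ of the $G$--scheme $\Spec\Sym(\cM^N)$. Its formation commutes with base change.

Over $S$ we have the \emph{standard pair}. Here $\cM$ is the dual of $S^N$, the quotient $\cQ$ is the image of $\mathbf T(\cM)$ in the coordinate ring of $G$, and $\mathbf Z(\cM,\cQ)=G$. Twisting the standard pair by $E$ gives a pair over $U$ with associated scheme $E$. Extend it in any way to a pair $(\cM,\cQ)$ over $R$. Step 1 identifies its restriction to $U_n$ with the standard pair, compatibly in $n$.
\smallskip

\emph{Step 3: patching.} Let $C\subset\PP^2_S$ be the curve $x^ay^b=c\,w^{a+b}$, and let $o$ be the point $(0:0:1)$ of its closed fibre. Then $\wdh\cO_{C,o}=R$. Let $C_n$ be the reduction of $C$ modulo $\n^n$. By formal gluing \cite[Tag 05ES]{St}, the pair $(\cM,\cQ)$ over $R_n$ and the standard pair over $C_n\setminus\{o\}$ glue along $U_n$ to a pair over $C_n$. These pairs are compatible. By Grothendieck's existence theorem \cite[5.1.4]{EGA3} they come from a pair $(\cM',\cQ')$ over $C$.

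Finite modules over the completed local rings of $C$ at closed points are $\n$--adically complete. Hence $(\cM',\cQ')$ becomes $(\cM,\cQ)$ over $\wdh\cO_{C,o}$, and it becomes the standard pair over the completed local ring at every other closed point.

The set $Z=\Spec R\setminus U$ meets $V(\n R)$ at most in the closed point, so it is finite over $S$. Its image $Z'$ in $C$ is therefore closed. Since $\dim Z\le\dim R-2<\dim S$, the set $Z'$ misses the generic fibre of $C\to\Spec S$. The completed local rings above are flat over $C$ and cover it. By faithful flatness, $\scE=\mathbf Z(\cM',\cQ')$ is thus $G$--stable and a $G$--torsor over $C\setminus Z'$. It induces $E_K$ over $K$, and it is trivial along the section $(1:0:0)$ of $C$.
\smallskip

\emph{Step 4: conclusion.} Let $L$ be the fraction field of $S$. The affine part of $C_L$ is $\bbA^1_L$ or, as $a$ and $b$ are coprime, $\mathbb G_{m,L}$. So the normalization of $C_L$ is $\PP^1_L$, and the pole of $x$ is a rational point over $(1:0:0)$. By \ref{line}, $\scE$ is trivial over the function field of $C_L$. This field is contained in $K$, so $E_K$ is trivial.
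\end{proof}

\begin{proof}[Proof of Theorem~\ref{pur}]
The left map is bijective by [XXIV, 8.1]. The right map is injective by the henselian case of the Grothendieck--Serre conjecture, see the proof of \ref{nis}. It remains to extend a given $\xi\in H^1_{\rm nr}(K,G)$.

By \ref{big}, $\xi$ comes from a big open, so it stays unramified over $\wdh R$. Suppose that it extends to $\wdh R$. The extension comes from a torsor $E_0$ over $R$. An isomorphism between $\xi$ and $E_0$ over the fraction field of $\wdh R$ is, after clearing denominators, a solution in $\wdh R$ of a system of polynomial equations and one inequation over $R$. By Artin approximation \cite[Tag 07QY]{St}, there is a solution in $R$. So we may assume that $R$ is complete.

We will use the fact, familiar from Weierstrass preparation, that for a non-zero $\varphi\in k[[t,w_1,\dots,w_m]]$ there are positive integers $N_j$ with
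\begin{equation}\label{weier}
\varphi(t,t^{N_1},\dots,t^{N_m})\ne0 .
\end{equation}
In cases \ref{pur2} and \ref{pur3} we fix a Cohen ring $\Lambda\to R$ of $k$.
\smallskip

\ref{pur1} By Theorem~\ref{main}\ref{maina}, $\xi$ extends to $R_\q$, where $\q$ is generated by the maximal ideal of $R_0$. If $m=0$ we are done. Otherwise \ref{big} shows that $\xi$ extends to a big open $U$ containing $\q$. The complement of $U$ meets $V(\q)=\Spec k[[w_1,\dots,w_m]]$ inside the zero set of a non-zero series. By \eqref{weier}, after substitutions $w_j\mapsto w_j-w_1^{N_j}$ for $j\ge2$, the set $U$ contains the prime $(\q,w_2,\dots,w_m)$. Apply Proposition~\ref{patch} with $S=R_0[[w_2,\dots,w_m]]$ and $(a,b,c)=(0,1,0)$.
\smallskip

\ref{pur2} Extend $\xi$ to a big open with complement $Z$, and put $n=\dim R$. A smooth isotropic vector lies in a hyperbolic plane. So there is a regular system of parameters $x,y,z_1,\dots,z_{n-2}$ with
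\[ p\equiv xy \pmod{(z_1,\dots,z_{n-2})+\m^3}. \]
We have $\dim Z\le n-2$. By prime avoidance we can change the $z_i$ successively by elements of $\m^2$ so that $Z\cap V(z_1,\dots,z_{n-2})\subset\{\m\}$.

Put $S=\Lambda[[z_1,\dots,z_{n-2}]]$. Then $R=S[[x,y]]/(F)$, where $F$ reduces modulo $\n$ to $xy$ plus terms of order $\ge3$. By Hensel's lemma, $F$ has a critical point with coordinates in $\n$, which we move to the origin. Then
\[ F=\alpha x^2+\beta xy+\gamma y^2-c, \]
where $c\in\n$, the series $\beta$ is a unit, and the series $\alpha,\gamma$ are non-units. By Hensel's lemma again, $\alpha x^2+\beta xy+\gamma y^2$ is a product of two new coordinates. Thus $R\cong S[[x,y]]/(xy-c)$, and $c\ne0$ because $R$ is a domain. The generic points of $V(\n R)$ lie outside $Z$, so Proposition~\ref{patch} applies.
\smallskip

\ref{pur3} Write $u=u_0u_1$ with $u_0\in\Lambda^\times$ and $u_1\in1+\m$. If $a_i$ is prime to $p$, we can absorb an $a_i$--th root of $u_1$ in $x_i$. Completing the $x_i$ to a regular system of parameters, we get
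\[ R=\Lambda[[x_1,\dots,x_r,w_1,\dots,w_m]]/(x_1^{a_1}\cdots x_r^{a_r}-\varpi),\qquad \varpi=p/u_0. \]
For $r\le3$ this is covered by \ref{pur1}, so let $r=4$.

By Theorem~\ref{main}\ref{maina}, $\xi$ extends to the semilocal ring of $R$ at $\q_1=(x_2,x_3,x_4)$ and $\q_2=(x_1,x_3,x_4)$. Hence it extends to a big open $U$ containing both primes. For $i=1,2$, the complement of $U$ meets $V(\q_i)=\Spec k[[x_i,w]]$ inside the zero set of a non-zero series $\varphi_i$. Apply \eqref{weier} to $\varphi_1(t,w)\varphi_2(t,w)$, and replace $w_j$ by $w_j-x_1^{N_j}-x_2^{N_j}$. Then $U$ contains both primes $(\q_i,w_1,\dots,w_m)$.

Put $h=\gcd(a_1,a_2)$ and
\[ S=\Lambda[[c,x_3,x_4,w_1,\dots,w_m]]/(c^{\,h}x_3^{a_3}x_4^{a_4}-\varpi). \]
This ring is regular, and $R=S[[x_1,x_2]]/(x_1^{a_1/h}x_2^{a_2/h}-c)$. The two primes above are the generic points of $V(\n R)$. Proposition~\ref{patch} finishes the proof.
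\end{proof}

\begin{cor}[A local-global principle]
Let $R$ and $G$ be as in Theorem~{\rm\ref{pur}}, with $\dim R\ge1$.
\begin{enumerate}[label={\rm(\alph*)}]
\item A $G$--torsor over $K$ is trivial if it is trivial over the completion of $K$ at every prime of height one of $R$.
\item If $k$ is finite or separably closed, then $H^1_{\rm nr}(K,G)=1$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) By formal gluing the torsor is unramified, so it comes from a torsor $E$ over $R$. Let $t$ be a regular parameter. We apply the henselian case of the Grothendieck--Serre conjecture twice. First, $E$ is trivial over the completion of $R_{(t)}$, hence generically trivial over $R/tR$. Second, $E$ is then trivial over $R/tR$. By Hensel's lemma, $E$ is trivial.

(b) In both cases $H^1(k,G)=1$; for finite $k$ this is Lang's theorem.
\end{proof}

\textbf{Remark.} The bounds $3$ in \ref{pur}\ref{pur1} and $4$ in \ref{pur}\ref{pur3} enter only through Theorem~\ref{main}\ref{maina}, which is applied to rings that are not henselian. The proof of that theorem uses that a reflexive sheaf on a regular threefold has isolated singularities. We do not know how to extend it to higher dimension.

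\appendix
\section{Divisors over which a smooth scheme has a section}\label{app}

The following Bertini type statement was used in the proof of \ref{ind}. Over finite fields we rely on torsion in Picard groups, a device from the theory of Skolem problems \cite{MB1}.

\begin{prop}\label{div}
Let $W$ be a regular integral scheme, projective over a noetherian semilocal ring $R$. Assume that the union $W_0$ of its closed fibres has dimension $1$, and let $y$ be a non-isolated closed point of $W_0$. Let $Y\to W$ be smooth and projective, and let $x\in Y(k(y))$ lie over $y$. Finally, let $\Sigma\subset W\setminus W_0$ be a finite set, none of whose points specializes to another.

Then there exist an effective Cartier divisor $D\subset W$, finite over $R$, with $y\in D$ and $D\cap\Sigma=\emptyset$, and a section $D\to Y$ with value $x$ at $y$.
\end{prop}

\begin{proof}
\emph{Step 1: a finite cover.} Replace $Y$ by its connected component through $x$. Choose a finite set of closed points of $W_0$ which contains $y$ and meets every irreducible component. In each fibre of $Y$ over this set, choose a finite \'etale complete intersection of hypersurfaces, passing through $x$ in the fibre over $y$. By Bertini's theorem (\cite[Thm.~1.2]{Po} over finite fields) we can do so with the same large degrees in all these fibres.

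Lifting the equations, we find an open $V\subset W$ containing the chosen points and a closed subscheme $V'\subset Y_V$ which contains $x$ and is a finite \'etale cover of $V$. Let $\rho\colon W'\to W$ be the normalization of $W$ in $V'$. It is finite, so $W'$ carries an ample line bundle $\mathcal L$. Let $C$ be the reduced preimage of $W_0$. Let $\Phi\subset C$ be the finite set consisting of the points outside $V'$, the isolated points, and the points over $y$ other than $x$. Note that $x\notin\Phi$.
\smallskip

\emph{Step 2: a section on $C$.} We claim that some positive power of $\mathcal L|_C$ has a section $\sigma$ whose zero set
\begin{equation}\label{claim}
\begin{gathered}
\text{is finite, contains $x$, avoids $\Phi$, and}\\
\text{maps injectively to $W$ with trivial residue field extensions.}
\end{gathered}
\end{equation}
Powers of $\sigma$ have the same zero set. So we may treat each residue field $\kappa$ of $R$ separately. For a fibre not containing $x$, omit everything that concerns $x$.

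Let $\kappa$ be infinite. For $m$ large, consider the space of sections of $\mathcal L^m|_C$ vanishing at $x$. Over $\bar\kappa$, vanishing at two distinct points not lying over $x$ imposes two independent conditions on this space. The pairs of such points with the same image in $W$ form a family of dimension $\le1$. So a general section vanishes on no such pair. A general section is also non-zero on $\Phi$ and on each component of $C$. Since $k(x)=k(y)$, the zero set of a general $\kappa$--rational section thus maps to $W$ injectively on geometric points. As $\rho$ is \'etale there, \eqref{claim} holds.

Let $\kappa=\mathbb F_q$, and let $C_j$ be the irreducible components of $C$ of dimension $1$. For suitable large $n$, the Weil bound gives at least $q^n/2$ points in $C_j(\mathbb F_{q^n})$. Only $O(nq^{n/2})$ of them have an image defined over a proper subfield. So we can choose closed points $c_j\in C_j\setminus\Phi$ which are regular on $C$, have the same residue fields as their images, and have distinct images different from $y$.

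Let $\Delta$ be an effective Cartier divisor on $C$ with support $\{x\}$, and put $\nu=\prod_j\deg c_j$. For a large multiple $m$ of $\nu$, there are integers $n_j>0$ such that
\[ \mathcal L^m|_C\big(-\nu\Delta-\textstyle\sum_jn_jc_j\big) \]
has degree zero on every $C_j$. Over a finite field such a line bundle has finite order. Hence a power of $\mathcal L|_C$ has a section with zero set $\{x\}\cup\{c_j\}_j$. This proves \eqref{claim}.
\smallskip

\emph{Step 3: the divisor.} A high power of $\sigma$ lifts to a section $\tilde\sigma$ on $W'$. For each point of $\rho^{-1}(\Sigma)$, a high power of $\mathcal L$ has a section which is non-zero at that point and vanishes on $C$ and at the other points of $\rho^{-1}(\Sigma)$. Adding such sections, we may assume that the zero scheme $D'$ of $\tilde\sigma$ avoids $\rho^{-1}(\Sigma)$.

The scheme $D'$ is proper over $R$ with finite closed fibres, hence finite over $R$. Its closed points lie in $V'$, so $D'\subset V'$. It is a Cartier divisor there, because every component of the regular scheme $V'$ contains a curve of $C$.

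The morphism $D'\to W$ is finite and unramified. By \eqref{claim}, its fibre over a closed point is empty or isomorphic to that point. So it is a closed immersion. Let $D$ be its image. Then $D'$ is a section of the \'etale morphism $V'\times_VD\to D$, hence open in $V'\times_VD$. It follows that $D$ is a Cartier divisor in $W$. The required section is $D\cong D'\subset Y$.
\end{proof}

\end{document}
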